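\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bD}{\mathbf D}
\newcommand{\bF}{\mathbf F}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\ii}{\mathrm i}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\res}{res}
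\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\step}[1]{\smallskip\underline{\textbf{Step #1}}.}

\title[Density of the deepest jumping loci]{Density of the deepest jumping loci on moduli spaces of parabolic connections and Hilbert's twenty-first problem for scalar equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 34M50, Secondary 14D20, 34M35, 34M60.}
\keywords{Fuchsian equation, Apparent singularity, Parabolic connection, Monodromy.}

\begin{document}

\begin{abstract}
A scalar Fuchsian equation with given singular points and given monodromy does not exist in general, unless apparent singularities are added. We show that they are unnecessary if an arbitrarily small error in the monodromy is allowed. This holds for equations of every order, for arbitrary fixed singular points if there are at most four of them, and for general fixed singular points otherwise. It follows that, for general exponents, the Schlesinger transforms of the deepest jumping loci are dense in the moduli space of parabolic connections for the classical topology.
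\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove that Hilbert's twenty-first problem for scalar equations can be solved to any precision without apparent singularities. The problem asks for a Fuchsian differential equation with given singular points and given monodromy. For Fuchsian \emph{systems} it is solvable if the monodromy is irreducible, and Bolibruch found reducible counterexamples \cite{AB}. For \emph{scalar equations} there is an obstruction which goes back to Poincar\'e \cite{Poi}. Equations of order $r$ with $n$ given singular points on $\bP^1$ have
\[
N=\tfrac12(n-2)r(r-1)-r+1
\]
fewer parameters than monodromy representations. The classical remedy is to add $N$ apparent singularities \cite{Oht}. With their dual parameters they give coordinates on an open set of the moduli space of parabolic connections, which has dimension $2N$ \cite{DM}. Komyo and Saito \cite{KS} showed, for $r=2$ and $n=5$, how the two apparent singularities collide when the type of the underlying bundle jumps. See \cite{DFT} for this phenomenon on compact curves. The equations with no apparent singularity lie in the deepest jumping locus, and form a subvariety of dimension $N$.

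For $r=2$ the missing parameters can also be supplied by moving the singular points. The representations obtained by varying the complex structure were determined by Gallo--Kapovich--Marden \cite{GKM} for compact surfaces and by Faraco--Gupta \cite{FaG} for punctured ones. For $r\ge3$ this is not enough, since $n-3<N$. In this paper $r$ is arbitrary and the singular points do not move. The only remaining freedom is discrete: the local exponents can be shifted by integers. We show that it compensates for all $N$ missing parameters in the sense of approximation.

Let $n\ge3$, and let $\cT_n$ be the space of tuples $\bt=(t_1,\dots,t_n)$ of distinct points of $\bP^1$ with $t_n=\infty$. Put $S=\{t_1,\dots,t_n\}$ and
\[
R_r(\bt):=\Hom(\pi_1(\bP^1\setminus S),\GL_r(\bC))\cong\GL_r(\bC)^{n-1}.
\]
Let $\cF_r(\bt)\subset R_r(\bt)$ be the set of monodromy representations, in all bases, of scalar Fuchsian equations of order $r$ which have no singular point outside $S$. It has measure zero when $N>0$. Density always refers to the classical topology.

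\begin{Thm}[Theorems \ref{good} and \ref{dense}]\label{main}
There is an open set $\cT_n^\circ\subset\cT_n$, whose complement has measure zero and is empty for $n\le4$, such that $\cF_r(\bt)$ is dense in $R_r(\bt)$ for all $\bt\in\cT_n^\circ$ and all $r\ge1$.
\end{Thm}

For example, every pair of invertible $r\times r$ matrices is a limit of monodromies of Fuchsian equations singular only at $0,1,\infty$. For $n\ge5$ we do not know whether the exceptional set can be removed. For arbitrary $\bt$, the theorem solves the problem after an arbitrarily small change of both the points and the monodromy.

Let $M(\bxi)$ be the moduli space of rank $r$ parabolic connections with poles at $S$ and exponents $\bxi$. For general $\bxi$, Schlesinger transformations identify $M(\bxi)$ with $M(\bxi+\mathbf k)$ for every $\mathbf k\in\bZ^{rn}$. Let $\Op(\bxi+\mathbf k)\subset M(\bxi+\mathbf k)$ be the locus, possibly empty, of scalar equations without apparent singularities (see \ref{Fuchs}). For $r=2$ and $n=5$ the nonempty ones are, up to a twist, the jumping loci $M^1\cong\bC^2$ of \cite{KS}.

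\begin{Thm}[Section \ref{fixed}]\label{main2}
Suppose that $\bt\in\cT_n^\circ$ and $N>0$. For $\bxi$ in a residual set, the Schlesinger transforms of the loci $\Op(\bxi+\mathbf k)$, $\mathbf k\in\bZ^{rn}$, have dense union in $M(\bxi)$.
\end{Thm}

The approximating equations have large exponents. By the Borsuk--Ulam theorem we find real charges at $S$ whose logarithmic potential has all its critical points on one level. When the exponents tend to infinity in the direction of these charges, the monodromy decomposes into Stokes data at the critical points and diagonal gluing parameters. We prove that the Stokes data can be approximated at all critical points at once, by an induction which raises the order by one. Corrections of logarithmic size in the exponents then allow us to prescribe the gluing parameters.

Several ideas are borrowed. The description of local systems by flags is due to Fock and Goncharov \cite{FG}. In rank two, the asymptotics of such coordinates for a large parameter are known from exact WKB analysis \cite{GMN,All}. Our induction is in the spirit of the caterpillar limit of Stokes matrices studied by Xu \cite{Xu} for another class of equations. Large integer parameters also produce a density theorem, in the moduli space of curves, in the work of Baba and Gupta \cite{BG}. We do not use the results of these papers, and the asymptotic estimates which we need are proved below.

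Section 2 contains the notation and two analytic lemmas. In Section 3 we construct the charges and define $\cT_n^\circ$. In Section 4 we prove the density of the Stokes data. In Section 5 we glue the local equations and prove Theorems \ref{main} and \ref{main2}. The case $r=1$ is trivial, so we assume $r\ge2$.

\section{Preliminaries}

In \ref{Fuchs} we recall the relation between Fuchsian equations and parabolic connections. In \ref{rec} and \ref{tun} we prepare two lemmas, each of which is used both locally and globally.

\subsection{Fuchsian equations and parabolic connections}\label{Fuchs}
Put $T(z)=\prod_{i<n}(z-t_i)$ and $\partial=d/dz$. The Fuchsian operators of order $r$ with no singular point outside $S$ are
\begin{equation}\label{oper}
L=\partial^r+\sum_{k=1}^r q_kT^{-k}\partial^{r-k},\qquad q_k\in\bC[z],\quad \deg q_k\le k(n-2).
\end{equation}
The unknowns $f,Tf',\dots,T^{r-1}f^{(r-1)}$ turn $Lf=0$ into a logarithmic connection on $\bigoplus_{k=0}^{r-1}\cO(k(n-2))$. This is the most unbalanced type possible for an irreducible connection, because a gap greater than $n-2$ between consecutive degrees gives an invariant subbundle.

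Let $\bxi=(\xi_{ij})\in\bC^{rn}$ have integral sum. Assume that $\xi_{ij}-\xi_{ik}\notin\bZ$ for $j\ne k$, and that no sum of $s$ exponents from each point, $0<s<r$, is an integer. For $N>0$, the Riemann--Hilbert map is then a biholomorphism from $M(\bxi)$ to the space of conjugacy classes of representations with local eigenvalues $\exp(-2\pi\ii\xi_{ij})$ \cite{IIS,Ina}. It commutes with Schlesinger transformations. We denote by $\Op(\bxi)\subset M(\bxi)$ the set of connections which come from \eqref{oper}.

\subsection{Recessive subspaces}\label{rec}
Consider a linear system with piecewise continuous coefficients on $[\sigma_0,\sigma_1)$, where $\sigma_1\le\infty$. A space $E$ of solutions is \emph{recessive} if $|Y|/|\hat Y|\to0$ at $\sigma_1$ for all solutions $Y\in E$ and $\hat Y\notin E$. There is at most one recessive subspace of each dimension. The notion is not affected by a change of unknowns which is bounded and has bounded inverse. The next lemma is a form of the roughness of exponential dichotomies \cite{Cop}.

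\begin{Lem}\label{cone}
Let $\dot Y_1=AY_1+BY_2$, $\dot Y_2=CY_1+DY_2$, and let $0<\ve\le1/4$. Suppose that there is a function $g>0$ with $\int_{\sigma_0}^{\sigma_1}g=\infty$ such that
\[
\re\langle Dv,v\rangle-\re\langle Au,u\rangle\ge g\quad(|u|=|v|=1),\qquad \|B\|,\|C\|\le\ve g/2 .
\]
\begin{enumerate}
\item The solutions with $|Y_2|\le\ve|Y_1|$ on the whole interval form a recessive subspace $E$. It is a graph $Y_2=\Pi Y_1$ over the whole $Y_1$-space.
\item For every solution, $U=Y_2-\Pi Y_1$ satisfies $\dot U=(D-\Pi B)U$. If the solution is not in $E$, then $|Y_1|\le|U|$ near $\sigma_1$.
\item In a holomorphic family of such systems, $E$ is holomorphic. If systems satisfying the hypotheses with the same $\ve$ converge to another one, uniformly on compact subsets of its interval, then the subspaces $E$ converge.
\end{enumerate}
\end{Lem}

\begin{proof}
The ratio $\varrho=|Y_2|/|Y_1|$ satisfies $\dot\varrho\ge g(\varrho-\ve(1+\varrho^2)/2)$, which is positive at $\varrho=\ve$. So the cone $\varrho\le\ve$ is preserved backwards. Let $E$ be a limit point, as $\sigma\to\sigma_1$, of the spaces of solutions with $Y_2(\sigma)=0$. It stays in the cone, hence is a graph with $\|\Pi\|\le\ve$. The system becomes
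\[
\dot Y_1=(A+B\Pi)Y_1+BU,\qquad \dot U=(D-\Pi B)U,
\]
and the gap between the new diagonal blocks is at least $g/2$. Thus $E$ is recessive. Outside $E$ the ratio $\varrho_1=|Y_1|/|U|$ satisfies $\dot\varrho_1\le g(\ve-\varrho_1)/2$, which gives (2). A solution which stays in the cone has $|U|\le|Y_1|/2$, so it is in $E$. This proves (1). Now (3) follows from (1) by Montel's theorem and the compactness of the Grassmannian.
\end{proof}

In particular, suppose that $\dot Z=(\Lambda+B)Z$, where $\Lambda$ is diagonal, the real parts of its entries increase with gaps at least $g$, and $\|B\|\le\ve g/4$. Then there is a complete flag of recessive subspaces within $O(\ve)$ of the coordinate flag, and (3) applies to it.

\subsection{Adjustment of parameters}\label{tun}

\begin{Lem}\label{tune}
Let $\ell\colon\bC^k\to\bC^l$ be linear and surjective. Let $\tau_K$ be holomorphic maps from a ball centered at $0\in\bC^k$ to $(\bC^*)^l$. Suppose that $\log|\tau_K|/\log K\to\re\ell$, componentwise and uniformly, as $K\to\infty$. Then for every $\tau^*\in(\bC^*)^l$ there are points $a_K\to0$ with $\tau_K(a_K)=\tau^*$ for large $K$.
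\end{Lem}

\begin{proof}
Choose the branch of $\log(\tau_K/\tau^*)$ whose imaginary part at $0$ is bounded. By the Borel--Carath\'eodory inequality, $\log(\tau_K/\tau^*)/\log K\to\ell$ locally uniformly. Restrict to a complement of $\ker\ell$ and apply the inverse function theorem.
\end{proof}

\section{Geometric description of the charges}

Put $q=n-2$. For $\theta\in\bR^{n-1}$ we set $\theta_n=-\sum_{i<n}\theta_i$ and
\[
\omega_\theta(z)=\sum_{i<n}\frac{\theta_i}{z-t_i},\qquad h_\theta(z)=\sum_{i<n}\theta_i\log|z-t_i| .
\]

\begin{Def}
Let $\cT_n^\circ$ be the set of $\bt$ for which some $\kappa\in\bR^{n-1}$ has the following properties.
\begin{enumerate}
\item[(G1)] $\kappa_1\cdots\kappa_n\ne0$, the zeros $z_1,\dots,z_q$ of $\omega_\kappa$ are simple, and $h_\kappa(z_1)=\dots=h_\kappa(z_q)$.
\item[(G2)] The map $\Lambda\colon\bR^{n-1}\to\bR^q/\bR(1,\dots,1)$, $\theta\mapsto(h_\theta(z_\nu))_\nu$, is surjective.
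\item[(G3)] Some $\eta\in\ker\Lambda$ satisfies $\re(\alpha_\nu\omega_\eta(z_\nu))\ne0$ for all $\nu$, where $\alpha_\nu^{-2}=\omega_\kappa'(z_\nu)$.
\end{enumerate}
\end{Def}

These conditions are invariant under affine changes of $z$. Since $\Lambda$ is the derivative of the critical values with respect to $\kappa$, the implicit function theorem shows that $\cT_n^\circ$ is open.

\begin{Thm}\label{good}
The complement of $\cT_n^\circ$ has measure zero. It is empty for $n\le4$.
\end{Thm}

We prove this in \ref{small} and \ref{large}. In \ref{chainsec} we construct a local analogue of the charges.

\subsection{The charges for $n\le4$}\label{small}
For $n=3$, take $(t_1,t_2)=(0,1)$, $\kappa=(-1,-1)$ and $\eta=(1,0)$.

Let $n=4$, and suppose first that $t_1<t_2<t_3$ are real. For $(z_1,z_2)\in(t_1,t_2)\times(t_2,t_3)$ put $\omega_\kappa=-(z-z_1)(z-z_2)/T$. Then $\kappa_1,\kappa_2,\kappa_3<0$, and the $\alpha_\nu$ are real. Condition (G2) holds because $|z_1-t_1|\ne|z_2-t_1|$. The function $H=h_\kappa(z_2)-h_\kappa(z_1)$ is positive near $(t_1,t_2)$ and negative near $(t_2,t_3)$. So its zero set is a nonempty smooth analytic curve. Neither coordinate is constant on an arc of this curve, since $\partial^2H/\partial z_2^2=(z_2-z_1)/T(z_2)\ne0$, and likewise $\partial^2H/\partial z_1^2\neq0$. At a general point of the curve both zeros have nonzero velocity, and $\eta=\dot\kappa$ satisfies (G3).

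Next suppose that $t_1,t_2,t_3$ are not collinear. Let $z_0$ be the incenter of this triangle and put $c=1/T(z_0)$. The residues of $(z-z_0)^2/T$ at $t_1,t_2,t_3$ are positive, because $z_0$ is on the three bisectors. The map $\theta\mapsto\omega_\theta(z_0)$ is onto $\bC$. Hence, by a real perturbation of the residues, we can split the double zero so that $u=z_1-z_2$ is any small complex number, continuously in $u$. We have
\begin{align*}
h_\kappa(z_1)-h_\kappa(z_2)&=-\tfrac16\re(cu^3)+o(|u|^3),\\
h_\theta(z_1)-h_\theta(z_2)&=\re(u\,\omega_\theta(z_0))+o(|u|).
\end{align*}
So every small circle $|u|=\mathrm{const}$ contains a point where (G1) holds, and there $cu^3$ is asymptotically imaginary. Also (G2) holds, and $\ker\Lambda$ contains $\eta$ with $\omega_\eta(z_\nu)=\ii|u|/u+o(1)$. Then $(\alpha_\nu\omega_\eta(z_\nu))^2\sim\mp|u|^2/(cu^3)$ is not in $\bR_{\le0}$. This gives (G3).

\subsection{The charges for $n\ge5$}\label{large}
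We first look for charges in $\Theta=\{\theta\in\bR^{n-1}\mid\theta_1=0\}$. For $\kappa\ne0$, let $Z_\kappa\subset\bP^1$ consist of the zeros of $\omega_\kappa dz$ and of the points of $S$ which are not poles of $\omega_\kappa dz$.

\begin{Prop}\label{BU}
For every $\bt$ there is $\kappa\in\Theta\setminus\{0\}$ such that $h_\kappa$ is constant on $Z_\kappa$.
\end{Prop}

\begin{proof}
The unit sphere of $\Theta$ has dimension $n-3$. For $I\subset S$ with $2\le|I|\le n-2$, let $U_I$ be the set of $\kappa$ on this sphere with the following property: some component of a level set of $h_\kappa$ is a Jordan curve disjoint from $S\cup Z_\kappa$, and the side towards which $h_\kappa$ increases meets $S$ exactly in $I$. This set is open, and $-U_I=U_{S\setminus I}$. The flux through the curve shows that $\sum_{t_i\in I}\kappa_i<0$ on $U_I$. Hence $U_I\cap U_{S\setminus I}=\emptyset$. Disjoint Jordan curves give at most $n-3$ partitions of $S$ into two parts of size at least two. So each $\kappa$ lies in at most $n-3$ of the sets $U_I$.

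Choose vectors $v_I=-v_{S\setminus I}\in\bR^{n-3}$ such that any $n-3$ of them, attached to different partitions, are independent. Let $\varphi_I$ be the distance to the complement of $U_I$. The map $\sum_I\varphi_Iv_I$ is odd, so it has a zero $\kappa$ by the Borsuk--Ulam theorem. This $\kappa$ lies in no $U_I$.

Suppose that $h_\kappa$ takes different values at two points of $Z_\kappa$. Then a component of a general intermediate level set separates them. On each side of this curve the number of poles of $\omega_\kappa dz$ exceeds the number of zeros by one, by the Poincar\'e--Hopf theorem. Each side meets $Z_\kappa$, and therefore contains at least two points of $S$. Thus $\kappa$ lies in some $U_I$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{good} for $n\ge5$]
\step1 We show that for almost all $\bt$ the charges of Proposition \ref{BU} are nondegenerate. Fix which points of $S$ are poles, say $a\le n-1$ of them, and fix the orders of the differential at the $b$ points of $Z_\kappa$. Differentials with such marked points, with complex residues and modulo M\"obius transformations, form a complex manifold of dimension $a+b-2$.

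On this manifold, $a-1$ residues and $b-1$ integrals between the points of $Z_\kappa$ are local coordinates. This is well known (see \cite{Boi}), and we recall the reason. Suppose that a first order deformation preserves these numbers, and let $F$ be a primitive whose values at the $b$ points are stationary. Then $\dot F$ is a rational function, and $-(\dot F/\omega)\partial_z$ is a holomorphic vector field on $\bP^1$ which equals the velocity at each marked point. So the deformation is trivial.

Consequently the differentials with real residues and with $h$ constant on $Z_\kappa$ form, modulo real scalars, a real analytic manifold of dimension $a+b-3$. We have $a+b\le n+a-2\le2n-3$. Equality holds only if $t_2,\dots,t_n$ are poles and the zeros $z_2,\dots,z_q$ are simple and different from $z_1:=t_1$. Let $\mathcal L$ be the manifold of this type. It has the same dimension $2n-6$ as the moduli space of $\bt$. By Sard's theorem, for almost all $\bt$ the vector $\kappa$ gives a point of $\mathcal L$ at which the map to the moduli space is a local diffeomorphism. Then the map $\Lambda$, defined on $\Theta$ with these points $z_\nu$, has kernel $\bR\kappa$. Since $\dim\Theta=q$, it is surjective.

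\step2 At such a point and for $\nu\ge2$, there are unique real numbers $\mu_{\nu l}$ with
\begin{equation}\label{mu}
\re(\alpha_\nu\omega_\theta(z_\nu))=\sum_{l=1}^q\mu_{\nu l}h_\theta(z_l)\quad(\theta\in\Theta),\qquad\sum_l\mu_{\nu l}=0,
\end{equation}
because the left side vanishes at $\theta=\kappa$. Put
\[
g_\nu(z)=\re\frac{\alpha_\nu}{z_\nu-z}-\sum_{l\ge2}\mu_{\nu l}\log|z_l-z| .
\]
We claim that the points with $\mu_{\nu1}=g_\nu(t_1)=0$ have measure zero in $\mathcal L$. Keep $\omega_\kappa$ fixed and move $t_1$ along its level curve. This changes only one of the coordinates of Step 1. Whenever $\mu_{\nu1}=0$, the other coefficients in \eqref{mu} are determined by $\omega_\kappa$ alone. By Fubini's theorem, it is enough to show that the resulting function $g_\nu$ does not vanish on an arc of the level curve.

Suppose that it does. Then the nonconstant rational function $\partial_zg_\nu/\partial_zh_\kappa$ is real on the arc, so the arc is algebraic. Consider the smooth projective model of its complexification, on which $z$ and $\bar z$ are meromorphic functions. The identity $dg_\nu=0$ shows that the differential of $\alpha_\nu/(z_\nu-z)+\bar\alpha_\nu/(\bar z_\nu-\bar z)$ has only simple poles. Hence this function is constant. So the arc lies on a circle or a line through $z_\nu$ with tangent direction $\ii\alpha_\nu$. By analytic continuation $h_\kappa$ is constant on all of it. This is impossible, since $h_\kappa(z_\nu+\ii\alpha_\nu s+O(s^2))=h_\kappa(z_\nu)-s^2/2+O(s^3)$. The claim follows, and we discard the corresponding null set of $\bt$.

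\step3 We put a small charge at $t_1$. Let $\Theta_1$ be a complement of $\bR\kappa$ in $\Theta$, let $\mathbf e=(1,0,\dots,0)$, and replace $\kappa$ by $\kappa+\ve\mathbf e+\theta$ with $\ve<0$ and $\theta\in\Theta_1$. The zeros $z_l$ are analytic in $(\ve,\theta)$, and $z_1-t_1$ is $\ve$ times a nonvanishing analytic function. The critical values are analytic, apart from a term $\ve\log|\ve|$ in the first one. We treat this term as an independent variable. The implicit function theorem then gives $\theta=O(\ve\log|\ve|)$ for which (G1) holds. Condition (G2) holds by continuity.

Let $\eta\in\mathbf e+\Theta_1$ be in the kernel of the new map $\Lambda$. It has size $O(|\log|\ve||)$. Hence $\omega_\eta(z_1)\sim1/(z_1-t_1)$ and $(\alpha_1\omega_\eta(z_1))^2\sim-1/\ve>0$. For $\nu\ge2$, the relation \eqref{mu} persists on $\Theta_1$ with coefficients changed by $O(\ve\log|\ve|)$. Therefore
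\[
\re(\alpha_\nu\omega_\eta(z_\nu))=g_\nu(t_1)-\mu_{\nu1}\log|z_1-t_1|+o(1).
\]
By Step 2 this is nonzero for small $\ve$, and we obtain (G3).
\end{proof}

\subsection{Interlacing charges on the real line}\label{chainsec}

\begin{Prop}\label{chain}
There are sets $X_p\subset\bR$, $0\le p\le r-1$, with $|X_p|=p$ and $X_p=-X_p$, which have the following properties for $p\le r-2$. Put $P_p=\prod_{\xi\in X_p}(x-\xi)$.
\begin{enumerate}
\item $X_p$ and $X_{p+1}$ interlace strictly. Thus
\[
\omega_p:=P_{p+1}/P_p=x+\sum_{\xi\in X_p}\frac{\kappa_\xi}{x-\xi},\qquad\kappa_\xi=\kappa_{-\xi}<0 .
\]
\item $h_p:=\re x^2/2+\sum_{\xi\in X_p}\kappa_\xi\log|x-\xi|$ is constant on $X_{p+1}$.
\item The functions $1$, $x$ and $\log|x-\xi|$, $\xi\in X_p$, span the real functions on $X_{p+1}$.
\end{enumerate}
\end{Prop}

\begin{proof}
We construct the sets by induction, for a small parameter $\ve>0$. Let $k=\lfloor p/2\rfloor$, and suppose that the positive points of $X_p$ are $\sqrt{u_a}$, $1\le a\le k$, with $u_a\asymp\ve^a$. Put $X_{p+1}=\{\pm\sqrt{v_a}\mid1\le a\le k+1\}$, where $v_a=(1+\gamma_a)u_a$ with $\gamma_a\in[3,4]$ for $a\le k$. We take $v_{k+1}=0$ if $p$ is even, and $v_{k+1}=\ve^{k+1}$ if $p$ is odd. Then (1) holds.

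In the variable $u=x^2$ we have
\[
2\omega_p\,dx=\frac{u-v_{k+1}}u\prod_{a\le k}\frac{u-v_a}{u-u_a}\,du .
\]
Divide $h_p(\sqrt{v_a})-h_p(\sqrt{v_{a+1}})$ by $\frac12u_a\prod_{b<a}(1+\gamma_b)$. As $\ve\to0$, the quotient tends uniformly to
\[
\mathrm{p.v.}\int_0^{1+\gamma_a}\frac{s-1-\gamma_a}{s-1}\,ds=1+\gamma_a-\gamma_a\log\gamma_a .
\]
This is positive at $\gamma_a=3$ and negative at $\gamma_a=4$. By the Poincar\'e--Miranda theorem we can choose the $\gamma_a$ so that (2) holds.

We prove (3) separately for even and odd functions. The $k\times k$ matrix with entries $\log|v_b-u_a|-\log|v_{k+1}-u_a|$ has diagonal entries $\log\gamma_a+o(1)$. Its entries are $O(\ve)$ for $b>a$ and $O(|\log\ve|)$ for $b<a$. So it is invertible, and $1$ and the $\log|x^2-u_a|$ span the even functions. For odd functions, consider
\[
\frac{\sqrt{u_a}}{2\sqrt{v_b}}\log\left|\frac{\sqrt{v_b}+\sqrt{u_a}}{\sqrt{v_b}-\sqrt{u_a}}\right|\qquad(v_b>0).
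\]
Up to $o(1)$, this is $0$ for $b<a$ and $1$ for $b>a$. For $b=a$ it is a number $\sigma_a$ in a fixed compact subset of $(0,1)$. If $p$ is even, the determinant is $\prod\sigma_a+o(1)$. If $p$ is odd, the function $x$ adds a column of ones, and the determinant is $\pm\prod(1-\sigma_a)+o(1)$. Both are nonzero.
\end{proof}

\section{Degenerating families near a critical point}

We fix the sets $X_p$. In \ref{level} we define a class of equations of order $s=r-p$ and their Stokes data. In \ref{reduction} and \ref{family} we compare consecutive values of $p$, first algebraically and then analytically. The density statement is proved in \ref{localsec}.

\subsection{Equations and data of level $p$}\label{level}

\begin{Def}
An \emph{operator of level $p$}, $0\le p\le r-1$, is an operator
\[
L=P_p\,(\partial-\lambda_s)\cdots(\partial-\lambda_1)+M,\qquad\partial=d/dx,\quad\lambda_j=c_jx+b_j .
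\]
Here $c_1<\dots<c_s$ are real, $b_j\in\bC$, and $M$ is a linear combination of the $x^l\partial^k$ with $k\le s-1$ and $k+l\le r-2$. The coefficient $M_{s-1}$ of $\partial^{s-1}$ in $M$ has degree less than $p$. We define the \emph{exponents} $e_\xi$ by $-M_{s-1}/P_p=\sum_{\xi\in X_p}e_\xi/(x-\xi)$, and we require that $e_\xi\notin\bZ$ and $\re e_\xi<0$.
\end{Def}

At $\xi\in X_p$ the companion system has a simple pole, whose residue has rank one and trace $e_\xi$. So the holomorphic solutions form a recessive hyperplane. The local monodromy is a \emph{reflection}, that is, it fixes a hyperplane pointwise and has determinant different from $1$. At infinity the vector $\tilde Y=(x^{-k}f^{(k)})_{k<s}$ satisfies $\tilde Y'=x(A_\infty+O(1/x))\tilde Y$, where $A_\infty$ has eigenvalues $c_1,\dots,c_s$. By Lemma \ref{cone}, each of the four half-axes has a complete recessive flag.

Let $V^\pm$ be the spaces of solutions on the upper and lower half-planes. Let $\iota_0,\dots,\iota_p\colon V^+\to V^-$ be the continuations through the intervals of $\bR\setminus X_p$, from left to right. Let $F^\pm\subset V^\pm$ be the recessive flags at $\pm\ii\infty$, and let $G^\pm\subset V^+$ be those at $\pm\infty$.

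\begin{Def}
A \emph{datum of level $p$} consists of $s$-dimensional spaces $V^\pm$, complete flags $F^\pm\subset V^\pm$ and $G^\pm\subset V^+$, and isomorphisms $\iota_0,\dots,\iota_p\colon V^+\to V^-$ such that each $\iota_{a-1}^{-1}\iota_a$ is a reflection. We put $\mu_a=\det(\iota_{a-1}^{-1}\iota_a)$.
\end{Def}

The data with $V^\pm=\bC^s$ form an irreducible variety $\cD_p$. For the datum of an operator we have $\mu_a=\exp(-2\pi\ii e_{\xi_a})$, where $\xi_1<\dots<\xi_p$ are the points of $X_p$. A datum of level $0$ amounts to four flags in one $r$-dimensional space.

\subsection{Reduction of data}\label{reduction}
Let $\bD$ be a datum of level $p\le r-2$. Let $\ell^\pm$ be the lines of $F^\pm$, and put $V'^\pm=V^\pm/\ell^\pm$. Let $H_0$ and $H_{p+1}$ be the hyperplanes of $G^-$ and $G^+$, and let $H_a$ be the fixed hyperplane of $\iota_{a-1}^{-1}\iota_a$ for $1\le a\le p$. On $H_a$ we write $\iota$ for whichever of $\iota_{a-1}$ and $\iota_a$ is defined.

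Assume that $\ell^+\not\subset H_a$ and $\ell^-\not\subset\iota H_a$ for all $a$. Then we have isomorphisms
\[
\iota'_a\colon V'^+\cong H_a\longrightarrow\iota H_a\cong V'^-\qquad(0\le a\le p+1).
\]
For $0\le m\le p$, let $\delta_m\colon V'^+\to\ell^+$ be the lift to $H_{m+1}$ minus the lift to $H_m$. The maps $\iota'_m$ and $\iota'_{m+1}$ agree on $\ker\delta_m$. We call $\bD$ \emph{general} if moreover $\det(\iota_m'^{-1}\iota'_{m+1})\ne1$ for all $m$. In that case the $\iota'_a$, the images of $F^\pm$, and the images of the flags induced by $G^-$ and $G^+$ in $H_0$ and $H_{p+1}$ form a datum $\bD'$ of level $p+1$. We call it the \emph{reduction} of $\bD$. After choosing a generator of $\ell^+$, we regard the $\delta_m$ as linear forms.

\begin{Lem}\label{alg}
Let $\bD'\in\cD_{p+1}$, let $\delta_m$ be linear forms defining the fixed hyperplanes of the $\iota_m'^{-1}\iota'_{m+1}$, and let $\mu\in(\bC\setminus\{0,1\})^p$. There is a general datum $\Psi(\bD',\delta,\mu)\in\cD_p$ with these invariants, depending continuously on them. Every general datum with these invariants is isomorphic to it. General data are dense in $\cD_p$.
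\end{Lem}

\begin{proof}
For a general datum, use $H_0$ and $\iota H_0$ to write $V^\pm=V'^\pm\oplus\bC$. Then $H_a$ is the graph of $\delta_0+\dots+\delta_{a-1}$. Similarly $\iota H_a$ is the graph of $\delta_0^-+\dots+\delta_{a-1}^-$, where $\delta_m^-=\tau_m\,\delta_m\circ\iota_m'^{-1}$ for some $\tau_m\in\bC^*$. We scale the generator of $\ell^-$ so that $\tau_0=1$. The map $\iota_m$ is determined on $H_m$ by $\iota'_m$ and on $H_{m+1}$ by $\iota'_{m+1}$, and the four flags are determined by those of $\bD'$.

Conversely these prescriptions are compatible on $H_m\cap H_{m+1}$ for any $\tau_m$. With respect to the equations of the graphs, $\iota_m$ acts from $V^+/H_m$ to $V^-/\iota H_m$ by $\tau_m\det(\iota_m'^{-1}\iota'_{m+1})$. Hence $\det\iota_m=\tau_m\det\iota'_{m+1}$. So the $\mu_a$ can be prescribed, and they determine the $\tau_m$ continuously. Finally, being general is a nonempty Zariski open condition.
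\end{proof}

\subsection{A degenerating family}\label{family}
Let $L'=P_{p+1}L_0+M$ be an operator of level $p+1$, where $L_0=(\partial-\lambda_{s-1})\cdots(\partial-\lambda_1)$. Let $y_0<\dots<y_p$ be the points of $X_{p+1}$, and let $e'_0,\dots,e'_p$ be the exponents. For $K\to+\infty$ we put
\begin{equation}\label{LK}
L_K=P_p\,(\partial-K\omega_p-\psi)L_0-KM,\qquad\psi=b+\sum_{\xi\in X_p}\frac{\psi_\xi}{x-\xi}.
\end{equation}
We assume that $b$ and $\psi_\xi$ are $O(\log K)$, that $\im\psi_\xi=O(1)$, and that $K\kappa_\xi+\psi_\xi\notin\bZ$. Then $L_K$ has level $p$, with $\lambda_s=Kx+b$ and $e_\xi=K\kappa_\xi+\psi_\xi$. For real $x$ put $h_\psi(x)=x\re b+\sum_\xi\re\psi_\xi\log|x-\xi|$.

\begin{Prop}\label{peel}
For large $K$ the datum of $L_K$ is general. In suitable bases of $V'^\pm$ and $\ell^+$, its reduction tends to the datum of $L'$, and
\begin{equation}\label{size}
\log\|\delta_m\|=C_K-h_\psi(y_m)-\re e'_m\,\log K+O(1),
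\end{equation}
where $C_K$ is independent of $m$. When $M$ varies in a small neighborhood, the $\delta_m$ are holomorphic in $M$ and these assertions hold uniformly.
\end{Prop}

\begin{proof}
Write $\omega=\omega_p$. The estimates below also apply to a convergent sequence of operators $M$, which gives the uniformity.

\step1 We separate the fast unknown. Put $Y=(f,\dots,f^{(s-2)})^t$ and $v=P_{p+1}^{-1}L'f$. Let $A$ be the companion matrix of $L'$, let $\bu$ be the last basis vector, and define a row vector $\bn$ by $P_{p+1}^{-1}Mf=\bn Y$. Then $v=L_0f+\bn Y$, and $L_Kf=0$ becomes
\begin{equation}\label{sys}
Y'=AY+v\bu,\qquad v'=(K\omega+\psi+\bn\bu)v+BY,
\end{equation}
where $B=\bn'+\bn A-\psi\bn$ and $\bn\bu=-\sum_me'_m/(x-y_m)$.

Choose a positive smooth function $\chi$ on $\bC\setminus X_{p+1}$ which is $|x-y_m|$ near $y_m$ and $1/|x|$ near $\infty$. Choose a positive smooth function $\langle x\rangle$ which is $1$ on a large disc and $|x|$ near $\infty$. Put $\tilde Y=(\langle x\rangle^{-k}f^{(k)})_{k\le s-2}$ and $\tilde v=\chi\langle x\rangle^{2-s}v$. Along a path with $|\dot x|=\chi$, the degree conditions on $M$ give
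\begin{equation}\label{scaled}
\dot{\tilde Y}=O(1)\tilde Y+O(1)\tilde v,\qquad
\dot{\tilde v}=\bigl((K\omega+\psi)\dot x+O(1)\bigr)\tilde v+O(1+\chi|\psi|)\tilde Y .
\end{equation}
Fix a large $R$, and consider paths at distance at least $R/(2\sqrt K)$ from $X_{p+1}$. There $\zeta:=K\chi|\omega|$ is at least a constant times $R^2$, and $\chi|\psi|=o(\zeta)$. Call a path \emph{steep} if $\re(\omega\dot x)$ has constant sign and its absolute value is at least a fixed positive multiple of $|\omega\dot x|$. On a steep path ending at $X_p\cup\{\infty\}$, Lemma \ref{cone} applies with $g\asymp\zeta$ and $\ve=O(\sup(1+\chi|\psi|)/\zeta)$. For the paths used below, starting at $x$, this is
\begin{equation}\label{eps}
\ve(x)=O\Bigl(\frac{1+\varrho\log K}{K\varrho^2}\Bigr),\qquad\varrho=\min\{1,\operatorname{dist}(x,X_{p+1})\}.
\end{equation}

Let $J_0,\dots,J_{p+1}$ be the intervals of $\bR\setminus X_{p+1}$. From a point of $J_a$, the real path to $\xi_a$, or to infinity if $J_a$ is unbounded, is steep, and $h_p$ increases along it. Its recessive hyperplane is $H_a$. Hence $H_a$ is given on $J_a$ by $v=\Pi_aY$, with $|\tilde v|\le\ve(x)|\tilde Y|$.

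Since $\im\omega\ge\im x$ on the upper half-plane, $h_p$ decreases along upward vertical lines. These lines, preceded if necessary by a short oblique segment, give steep paths to $\ii\infty$ from the following points:
\begin{enumerate}
\item[(a)] the points of a fixed compact subset of $\{\im x\ge0\}\setminus(X_p\cup X_{p+1})$, and the points of $\ii[1,\infty)$;
\item[(b)] the points $y_m+\ii\varrho$ with $\varrho\ge R/\sqrt K$;
\item[(c)] the points $y_m\pm R/\sqrt K$, which we first join to $y_m+\ii R/\sqrt K$.
\end{enumerate}
Far from the origin we can join all these paths to the imaginary axis. So at these points $\ell^+$ is given by $Y=\Xi v$, with $|\tilde Y|\le\ve(x)|\tilde v|$. The same holds for $\ell^-$ in the lower half-plane. In particular $\ell^+\not\subset H_a$ and $\ell^-\not\subset\iota H_a$.

\step2 We show that the reduction converges. The vector $Z=Y-\Xi v$ identifies $V'^+$ with the space of solutions of
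\begin{equation}\label{quot}
Z'=(A-\Xi B)Z .
\end{equation}
We use $Z(\ii)$ as coordinates on $V'^+$, and $v(\ii)$ as a coordinate on $\ell^+$. We treat $V'^-$ in the same way at $-\ii$. These choices are holomorphic in $M$ by Lemma \ref{cone}.

At the points (a), the system \eqref{quot} tends uniformly, in the scaled unknowns, to the companion system of $L'$. On $H_a$, at a fixed point of $J_a\setminus X_p$, both the upper and the lower vector $Z$ are $(1+o(1))Y$. Hence $\iota'_a$ tends to the continuation of solutions of $L'$ through $J_a$. In particular the datum is general for large $K$. By Lemma \ref{cone}(2), the image of $F^+$ is the recessive flag of \eqref{quot}. The flags induced by $G^\pm$ are the recessive flags of $Y'=(A+\bu\Pi_a)Y$ for $a=0,p+1$. By Lemma \ref{cone}(3), these flags and the image of $F^-$ tend to those of $L'$.

\step3 We find the limit of $\delta_m$ near $y=y_m$. Put $e=e'_m$, $c=\omega'(y)>0$ and $\bn_0=\res_y\bn$, so that $\bn_0\bu=-e$. In the variable $X=\sqrt K(x-y)$ and the unknowns $Y$ and $W=K^{-1/2}L_0f$, the equation converges locally uniformly on $\bC$ to
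\[
dY/dX=W\bu,\qquad dW/dX=cXW+c\,\bn_0Y .
\]
In the limit $\tilde v=|X|(W+\bn_0Y/X)$. The limit system is the direct sum of the constant solutions $Y\in\ker\bn_0$, $W=0$, and of the solutions $Y=\phi\bu$, $W=\phi'$ with
\begin{equation}\label{Hermite}
\phi''-cX\phi'+ce\,\phi=0 .
\end{equation}
By Lemma \ref{cone}(3), $H_m$, $H_{m+1}$ and $\ell^+$ tend to its recessive subspaces at $-\infty$, $+\infty$ and $\ii\infty$. By (c), the limit line lies in neither limit hyperplane.

The constant solutions have $\tilde v=0$, so they lie in both hyperplanes. They are the whole intersection. Otherwise a nonzero solution of \eqref{Hermite} would satisfy $|X\phi'|=O(|\phi|)$ at both ends of $\bR$, and would have polynomial growth. Integration by parts would give
\[
\int_\bR|\phi'|^2\exp(-cX^2/2)\,dX=ce\int_\bR|\phi|^2\exp(-cX^2/2)\,dX,
\]
contrary to $\re e<0$. Put $x_K=y+\ii R/\sqrt K$. We conclude that, in the coordinates $Z(x_K)$ on $V'^+$ and $\tilde v(x_K)$ on $\ell^+$, the form $\delta_m$ tends to a nonzero multiple of $\bn_0$.

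\step4 We compare these coordinates with those at $\ii$. Fix a small $\varrho_0$. By \eqref{scaled} and \eqref{eps}, the integral of $\|\Xi\|\,\|B\|$ over the segment from $y+\ii\varrho_0$ to $x_K$ is $O(R^{-2})+o(1)$. On $\ell^+$ we have $v'/v=K\omega+\psi+\bn\bu+B\Xi$. For the generator with $v(\ii)=1$, it follows that
\begin{equation}\label{vK}
\log|\tilde v(x_K)|=C'_K+Kh_p(y)+h_\psi(y)+\tfrac12(\re e-1)\log K+O(1),
\end{equation}
with $C'_K$ independent of $m$.

The residue of $A$ at $y$ is $-\bu\bn_0$. It has eigenvalue $e$ on $\bu$ and vanishes on $\ker\bn_0$. Let $Z$ be the solution of \eqref{quot} with $Z(y+\ii\varrho_0)=\bu$. Since $\re e<0$, Gronwall's inequality shows that $(\varrho/\varrho_0)^{-e}Z(y+\ii\varrho)$ stays close to $\bu$ on the segment, if $\varrho_0$ is small and $R$ is large. Hence
\[
|\bn_0Z(x_K)|\asymp|Z(x_K)|\asymp K^{-\re e/2}.
\]
The same estimate for $L'$ shows that the limit of $Z$ is not holomorphic at $y$. By Step 2, $\ker\delta_m$ tends to the hyperplane of holomorphic solutions. So $\|\delta_m\|\asymp|\delta_m(Z)|$ in the coordinates at $\ii$. By Step 3, this is comparable to $K^{-\re e/2}/|\tilde v(x_K)|$. Now \eqref{size} follows from \eqref{vK} and Proposition \ref{chain}(2).
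\end{proof}

\subsection{Simultaneous approximation of the data}\label{localsec}
The equations at the $q$ critical points will have to share some parameters. Fix $\gamma_1,\dots,\gamma_q>0$ and $\beta_1,\dots,\beta_q\in\bC$ such that the numbers $w_\nu=\re\beta_\nu$ are linearly independent over $\bQ$. Let $\cA_p$ be the real vector space of families $(e^{(\nu)}_\xi)\in\bC^{qp}$, indexed by $1\le\nu\le q$ and $\xi\in X_p$, such that $w_\nu^{-1}\re(e^{(\nu)}_\xi-e^{(\nu)}_{-\xi})$ is independent of $\nu$ for each $\xi$. By Kronecker's theorem, $\cA_p+\bZ^{qp}$ is dense in $\bC^{qp}$.

\begin{Def}
A tuple $(L^{(1)},\dots,L^{(q)})$ of operators of level $p$ is \emph{admissible} if its exponents belong to $\cA_p$ and $\lambda_j^{(\nu)}=\gamma_\nu c_jx+\beta_\nu d_j$, where $c_j,d_j$ are real and independent of $\nu$.
\end{Def}

\begin{Thm}\label{local}
For $0\le p\le r-1$, the data of admissible tuples, in all bases, are dense in $\cD_p^q$.
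\end{Thm}

\begin{proof}
We use descending induction on $p$. For $p=r-1$ the spaces $V^\pm$ are lines, and a datum is determined up to isomorphism by the $\mu_a$. The assertion follows from the density of $\cA_p+\bZ^{qp}$, after subtracting a large integer from all exponents.

Let $p\le r-2$, and let $\cU\subset\cD_p^q$ be a nonempty open set invariant under changes of bases. By Lemma \ref{alg} there are nonempty open sets $\cU'$ of $q$-tuples $(\bD',\delta)$ and $O\subset(\bC\setminus\{0,1\})^{qp}$ with $\Psi(\cU'\times O)\subset\cU$. The projection $(\bD',\delta)\mapsto\bD'$ is open. So by induction there is an admissible tuple $(L'^{(\nu)})$ of level $p+1$ whose data, with suitable bases and forms $\delta^{*(\nu)}_m$, lie in $\cU'$.

By Proposition \ref{chain}(3) there are $d\in\bR$ and a real vector $\theta\in\cA_p$ such that, for each $\nu$,
\begin{equation}\label{balance}
w_\nu d\,y_m+\sum_{\xi\in X_p}\theta^{(\nu)}_\xi\log|y_m-\xi|+\re e'^{(\nu)}_m\quad\text{is independent of }m .
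\end{equation}
Indeed, we solve for the even part of $y_m\mapsto\re e'^{(\nu)}_m$ separately for each $\nu$, with coefficients even in $\xi$. The odd part is $w_\nu$ times a function independent of $\nu$. We solve for that function once, and multiply by $w_\nu$.

Define $L_K^{(\nu)}$ by \eqref{LK}, with $\gamma_\nu K$ in place of $K$ and with
\[
b=\beta_\nu d\log K,\qquad\psi_\xi=\theta^{(\nu)}_\xi\log K+\varphi^{(\nu)}_\xi .
\]
We choose $\varphi\in\cA_p$, depending on $K$, so that the numbers $\mu_a^{(\nu)}$ give a point of $O$. Finitely many vectors $\varphi$ suffice for all $K$, because $\cA_p+\bZ^{qp}$ is dense and $(\bR/\bZ)^{qp}$ is compact. For large $K$ the tuple $(L_K^{(\nu)})$ is admissible. It remains admissible, with the same $\mu_a^{(\nu)}$, if the operators $M^{(\nu)}$ are changed.

Fix $\nu$ and omit it from the notation. Change the coefficient of $\partial^{s-2}$ in $M$ so that $e'_m$ becomes $e'_m+a_m$, with $a$ in a small ball of $\bC^{p+1}$. Choose vectors $u_m\notin\ker\delta^*_m$. By \eqref{size} and \eqref{balance},
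\[
\frac1{\log K}\log\left|\frac{\delta_m(u_m)}{\delta_0(u_0)}\right|\longrightarrow\re(a_0-a_m)\qquad(1\le m\le p).
\]
Lemma \ref{tune} gives $a=a_K\to0$ for which these ratios equal those of the $\delta^*_m$. After rescaling the generator of $\ell^+$, we have $\delta_m(u_m)=\delta^*_m(u_m)$ for all $m$. The reduction tends to the datum of $L'$, so the kernels of the $\delta_m$ converge and $\delta_m\to\delta^*_m$. We do this for every $\nu$. For large $K$, the resulting data lie in $\cU$ by Lemma \ref{alg}.
\end{proof}

\section{Density for Fuchsian equations}

Let $\bt\in\cT_n^\circ$, and fix $\kappa$ and $\eta$ satisfying (G1)--(G3). We write $\omega=\omega_\kappa$ and $h=h_\kappa-h_\kappa(z_1)$.

\begin{Thm}\label{dense}
The set $\cF_r(\bt)$ is dense in $R_r(\bt)$.
\end{Thm}

We describe representations by means of the graph $\Gamma=\{h=0\}$ in \ref{graph}, and we construct the equations in \ref{global}.

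\subsection{Description of the representations}\label{graph}
The function $h$ has no critical point outside $\Gamma$. So each component of $\bP^1\setminus(\Gamma\cup S)$ is a cylinder on which the gradient lines lead to one point of $S$. Thus $\Gamma$ is a connected four-valent graph with vertices $z_\nu$. Its faces are discs $\Omega_i\ni t_i$, and it is a deformation retract of $\bP^1\setminus S$. Each edge separates a face with $h>0$ from a face with $h<0$.

A \emph{framing} of a local system is a flat complete flag on each $\Omega_i\setminus\{t_i\}$, such that the two flags along each edge are in general position. The local systems which admit a framing are dense. Indeed, the loops around the two punctures adjacent to an edge belong to a free basis of the fundamental group. For a general representation, their images have distinct eigenvalues and eigenbases in general position.

Given a framing, choose a basis of the fiber at each vertex. The four corners give four flags, and we obtain a point $\bF$ of the product of $4q$ flag varieties. Along an oriented edge $e$, let $F$ and $F'$ be the flags of the positive and negative faces. The local system on $e$ is the sum of the lines $E_j=F_j\cap F'_{r+1-j}$. At the two ends we choose generators of these lines, as holomorphic functions of $\bF$ on a small open set. Then the transport along $e$ is given by numbers $\tau_{ej}\in\bC^*$. Conversely, any $(\bF,\tau)$ defines a framed local system, which depends continuously on $(\bF,\tau)$.

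Let $\mu_{ij}$ be the eigenvalue of the monodromy at $t_i$ on the graded piece which corresponds to $E_j$. It is the product of the $\tau_{ej}^{\pm1}$ over the edges of $\Omega_i$ and of a nonvanishing holomorphic function of $\bF$. Choose a spanning tree $\Gamma_0\subset\Gamma$. The other edges form a spanning tree of the dual graph, which we root at $\Omega_n$. Starting from its leaves, we can solve for their parameters $\tau_{ej}$ in terms of $\bF$, the parameters on $\Gamma_0$, and the $\mu_{ij}$ with $i<n$. By scaling the bases we can also make $\tau_{e1}=1$ on $\Gamma_0$. This proves the following lemma.

\begin{Lem}\label{chart}
Let $\cU\subset R_r(\bt)$ be a nonempty open set invariant under conjugation. There are a nonempty open set $\cV$ of points $\bF$, with a choice of generators, and numbers $\tau^*_{ej},\mu^*_{ij}\in\bC^*$, such that a framed local system belongs to $\cU$ whenever
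\begin{equation}\label{target}
\bF\in\cV,\qquad\tau_{ej}/\tau_{e1}=\tau^*_{ej}\quad(e\subset\Gamma_0,\ j\ge2),\qquad\mu_{ij}=\mu^*_{ij}\quad(i<n).
\end{equation}
\end{Lem}

\subsection{A family of equations with large exponents}\label{global}

\begin{proof}[Proof of Theorem \ref{dense}]
We construct an equation which satisfies \eqref{target}.

\step1 We define the family. By (G3) we can choose $\gamma_\nu>0$ so that the numbers $\beta_\nu=\sqrt{\gamma_\nu}\,\alpha_\nu\omega_\eta(z_\nu)$ have real parts linearly independent over $\bQ$. By Theorem \ref{local} there is an admissible tuple of level $0$,
\[
L^{(\nu)}=(\partial_x-\lambda^{(\nu)}_r)\cdots(\partial_x-\lambda^{(\nu)}_1)+\sum_{k=2}^r\sum_{l=0}^{k-2}a^{(\nu)}_{kl}x^l\partial_x^{r-k},
\]
whose flags, in suitable bases, give a point of $\cV$. Here $\lambda_j^{(\nu)}=\gamma_\nu c_jx+\beta_\nu d_j$. The half-axes correspond to the corners at $z_\nu$ through the coordinate
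\begin{equation}\label{coord}
z=z_\nu+\alpha_\nu\sqrt{\gamma_\nu/K}\;x .
\end{equation}

Let $\theta_1,\dots,\theta_r\in\bR^{n-1}$ be vectors, to be chosen in Step 4. Put
\[
\phi_j=Kc_j\,\omega+\sqrt K\,d_j\,\omega_\eta+(\log K)\,\omega_{\theta_j}+\sum_{i<n}\frac{\varphi_{ij}}{z-t_i},
\]
where the $\varphi_{ij}\in\bC$ are bounded and are chosen so that $\exp(2\pi\ii\res_{t_i}\phi_j)=\mu^*_{ij}$. In the coordinate \eqref{coord}, $\phi_j\,dz\to\lambda_j^{(\nu)}dx$ as $K\to\infty$. Define
\begin{equation}\label{globalL}
L_K=(\partial-\phi_r)\cdots(\partial-\phi_1)+\sum_{k=2}^r\sum_{l=0}^{k-2}K^{(k+l)/2}\,\omega^l\,T^{l+1-k}g_{kl}\,\partial^{r-k},
\end{equation}
where $g_{kl}$ is the polynomial of degree at most $n-3$ with
\[
(\alpha_\nu\sqrt{\gamma_\nu})^{k-l}\gamma_\nu^l\,T(z_\nu)^{l+1-k}g_{kl}(z_\nu)=a^{(\nu)}_{kl}\qquad(1\le\nu\le q).
\]
In the coordinate \eqref{coord}, the monic form of $L_K$ tends to $L^{(\nu)}$ locally uniformly. The function $\omega^lT^{l+1-k}g_{kl}$ has poles only at the $t_i$, of order at most $k-1$, and it is $O(z^{-k})$ at infinity. Hence $L_K$ has the form \eqref{oper}. Its exponents at $t_i$, $i<n$, are $\res_{t_i}\phi_j+j-1$.

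From now on we let the $a^{(\nu)}_{k,k-2}$ vary in a small ball around their given values. All estimates are uniform in this ball.

\step2 We diagonalize the equation away from the vertices. Let $\chi$ be a positive smooth function outside $S\cup\{z_1,\dots,z_q\}$, equal to $|z-a|$ near each finite point $a$ of this set and to $|z|$ near $\infty$. Put $\zeta=K\chi|\omega|$. Then $\zeta\asymp|x|^2$ near $z_\nu$, and $\zeta\asymp K$ elsewhere. We work where $\zeta$ exceeds a large constant. There $\phi_j/(K\omega)=c_j+O(\zeta^{-1/2})$, and this estimate can be differentiated by Cauchy's inequalities. Put
\[
Y_k=(K\omega)^{1-k}(\partial-\phi_{k-1})\cdots(\partial-\phi_1)f\qquad(1\le k\le r).
\]
The vector $((K\omega)^{-k}f^{(k)})_{k<r}$ is obtained from $Y$ by a unipotent triangular matrix, which is constant up to $O(\zeta^{-1/2})$. The equation becomes $Y'=(K\omega J+B^0)Y$. Here $J$ has diagonal entries $\phi_j/(K\omega)$, ones just above the diagonal, and zeros elsewhere. The term $B^0Y$ is $-(\omega'/\omega)\diag(0,\dots,r-1)Y$, plus
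\[
-K\omega\sum_{k,l}(\sqrt K\,T\omega)^{l-k}\,Tg_{kl}\cdot(K\omega)^{k-r}f^{(r-k)}
\]
in the last row. The factor $(\sqrt K\,T\omega)^{l-k}Tg_{kl}$ is $O(\zeta^{(l-k)/2})$, also near $\infty$. So $B^0=O(1/\chi)$.

Diagonalize $J$ by a unipotent upper triangular matrix. This matrix is again constant up to $O(\zeta^{-1/2})$. We obtain
\begin{equation}\label{diag}
Z'=(\diag(\phi_1,\dots,\phi_r)+B)Z,\qquad B=O(1/\chi),
\end{equation}
and near $z_\nu$ we have
\begin{equation}\label{bjj}
(z-z_\nu)B_{jj}=b_{\nu j}+O(\zeta^{-1/2}+|z-z_\nu|).
\end{equation}
In the last row only the terms with $l=k-2$ contribute to the constant $b_{\nu j}$. Their contribution is the first order perturbation of the eigenvalue $c_j$ of a companion matrix. Thus
\begin{equation}\label{b}
b_{\nu j}=b_j^0-\frac{\sum_{k=2}^r\gamma_\nu^{1-k}a^{(\nu)}_{k,k-2}\,c_j^{r-k}}{\prod_{l\ne j}(c_j-c_l)},
\end{equation}
where $b_j^0$ depends only on $c_1,\dots,c_r$.

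\step3 We determine the flags. At each $t_i$, including $\infty$, the exponents are $Kc_j\kappa_i+o(K)$, so their real parts are distinct. The recessive flag at $t_i$ is therefore flat on $\Omega_i\setminus\{t_i\}$. These flags will be our framing.

Starting near $z_\nu$, follow a half-axis of the coordinate $x$ up to a small fixed distance in $z$, and then follow a gradient line to $S$. Lemma \ref{cone} applies to \eqref{diag} on this path. On bounded parts of the half-axis, \eqref{diag} converges to the analogous system for $L^{(\nu)}$. Hence the four flags at $z_\nu$ tend to those of $L^{(\nu)}$, when solutions are identified by their $x$-derivatives at $x=0$. So for large $K$ we have a framing with $\bF\in\cV$, and it depends holomorphically on the parameters.

Next let $z$ be a point of an edge, and follow the gradient lines from $z$ into the two adjacent faces. In the flat metric $|\omega\,dz|$, the quantity $\zeta/K$ is comparable to the minimum of $1$ and the distance to the vertices. Along a gradient line this distance is at least the length traveled, since $h$ vanishes at the vertices. By the triangle inequality it is then at least half of its initial value. Lemma \ref{cone} shows that the two flags at $z$ are within $O(1/\zeta(z))$ of the two opposite coordinate flags. Hence $E_j$ is within $O(1/\zeta)$ of the $j$-th axis, and a generator of $E_j$ satisfies
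\begin{equation}\label{line}
Z_j'/Z_j=\phi_j+B_{jj}+O\bigl(1/(\chi\zeta)\bigr).
\end{equation}
In both faces $E_j$ corresponds to the exponent $Kc_j\kappa_i+o(K)$. So $\mu_{ij}=\mu^*_{ij}$ for $i<n$.

\step4 We adjust the gluing parameters. Let $e$ go from $z_\nu$ to $z_{\nu'}$. Integrate \eqref{line} along $e$ between two points at which the local coordinates $x$ have a fixed large modulus. The transport from these points to the vertices is bounded and has bounded inverse. We have $h=0$ on $e$, and $h_\eta(z_\nu)=h_\eta(z_{\nu'})$. So the terms of $\phi_j$ with the factors $K$ and $\sqrt K$ contribute $O(1)$ to the real part of the integral. With \eqref{bjj} we get
\[
\log|\tau_{ej}|=\Bigl(h_{\theta_j}(z_{\nu'})-h_{\theta_j}(z_\nu)+\tfrac12\re(b_{\nu j}-b_{\nu'j})\Bigr)\log K+O(1).
\]
The numbers \eqref{b} do not depend on the $\theta_j$. By (G2) we can choose $\theta_j$ so that, at the center of the ball, $h_{\theta_j}(z_\nu)-\frac12\re b_{\nu j}$ is independent of $\nu$.

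Let $\Delta_{\nu j}$ be the deviation of $b_{\nu j}$ from its value at the center. Then
\[
\frac{\log|\tau_{ej}/\tau_{e1}|}{\log K}\longrightarrow\tfrac12\re\bigl((\Delta_{\nu j}-\Delta_{\nu1})-(\Delta_{\nu'j}-\Delta_{\nu'1})\bigr).
\]
By \eqref{b} and Lagrange interpolation, the linear functions $\Delta_{\nu j}$ are subject only to the relations $\sum_j\Delta_{\nu j}=0$. Since $\Gamma_0$ is a tree, the linear functions on the right, for $e\subset\Gamma_0$ and $j\ge2$, are independent. By Lemma \ref{tune}, for large $K$ we can choose the parameters so that $\tau_{ej}/\tau_{e1}=\tau^*_{ej}$. Now \eqref{target} holds, and the monodromy of $L_K$ belongs to $\cU$.
\end{proof}

Theorem \ref{main} follows from Theorems \ref{good} and \ref{dense}.

\subsection{The jumping loci for fixed exponents}\label{fixed}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\mathcal E$ be the manifold of $n$-tuples of monic polynomials of degree $r$ whose roots have total product $1$. Let $\pi\colon R_r(\bt)\to\mathcal E$ be given by the characteristic polynomials of the local monodromies. The indicial polynomials define an affine surjection from the space of operators \eqref{oper} to the hyperplane given by the Fuchs relation. So the map from this space to $\mathcal E$ is open.

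Let $\cU$ run through a countable base of open sets of $R_r(\bt)$. The monodromy depends continuously on the operator, so $O_\cU=\pi(\cU\cap\cF_r(\bt))$ is open. By Theorem \ref{dense}, $\pi(\cU)\subset\overline{O_\cU}$. Take a point $c\in\mathcal E$ outside all the nowhere dense sets $\overline{O_\cU}\setminus O_\cU$. Every $\cU$ which meets $\pi^{-1}(c)$ then meets $\pi^{-1}(c)\cap\cF_r(\bt)$. Thus $\cF_r(\bt)\cap\pi^{-1}(c)$ is dense in $\pi^{-1}(c)$.

The exponents $\bxi$ which lie over such points $c$ and satisfy the conditions of \ref{Fuchs} form a residual set. An equation with monodromy in $\pi^{-1}(c)$ defines a point of $\Op(\bxi+\mathbf k)$ for some $\mathbf k\in\bZ^{rn}$. The theorem follows by the Riemann--Hilbert correspondence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All}
D.~G.~L.\ Allegretti, {\it Voros symbols as cluster coordinates}. J.\ Topol.\ {\bf 12} (2019), 1031--1068.

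\bibitem{AB}
D.~V.\ Anosov, A.~A.\ Bolibruch, {\it The Riemann--Hilbert problem}. Aspects of Mathematics E22, Vieweg, Braunschweig, 1994.

\bibitem{BG}
S.\ Baba, S.\ Gupta, {\it Holonomy map fibers of $\mathbb{CP}^1$-structures in moduli space}. J.\ Topol.\ {\bf 8} (2015), 691--710.

\bibitem{Boi}
C.\ Boissy, {\it Connected components of the strata of the moduli space of meromorphic differentials}. Comment.\ Math.\ Helv.\ {\bf 90} (2015), 255--286.

\bibitem{Cop}
W.~A.\ Coppel, {\it Dichotomies in stability theory}. Lecture Notes in Mathematics {\bf 629}, Springer, Berlin, 1978.

\bibitem{DFT}
D.\ Dinh, T.\ Figiel, J.\ Teschner, {\it Stratification of opers with apparent singularities and isomonodromic bubbling}. arXiv:2610.22326.

\bibitem{DM}
B.\ Dubrovin, M.\ Mazzocco, {\it Canonical structure and symmetries of the Schlesinger equations}. Comm.\ Math.\ Phys.\ {\bf 271} (2007), 289--373.

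\bibitem{FaG}
G.\ Faraco, S.\ Gupta, {\it Monodromy of Schwarzian equations with regular singularities}. arXiv:2109.04044.

\bibitem{FG}
V.\ Fock, A.\ Goncharov, {\it Moduli spaces of local systems and higher Teichm\"uller theory}. Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.\ {\bf 103} (2006), 1--211.

\bibitem{GMN}
D.\ Gaiotto, G.~W.\ Moore, A.\ Neitzke, {\it Wall-crossing, Hitchin systems, and the WKB approximation}. Adv.\ Math.\ {\bf 234} (2013), 239--403.

\bibitem{GKM}
D.\ Gallo, M.\ Kapovich, A.\ Marden, {\it The monodromy groups of Schwarzian equations on closed Riemann surfaces}. Ann.\ of Math.\ (2) {\bf 151} (2000), 625--704.

\bibitem{Ina}
M.\ Inaba, {\it Moduli of parabolic connections on curves and the Riemann--Hilbert correspondence}. J.\ Algebraic Geom.\ {\bf 22} (2013), 407--480.

\bibitem{IIS}
M.\ Inaba, K.\ Iwasaki, M.-H.\ Saito, {\it Moduli of stable parabolic connections, Riemann--Hilbert correspondence and geometry of Painlev\'e equation of type VI, I}. Publ.\ Res.\ Inst.\ Math.\ Sci.\ {\bf 42} (2006), 987--1089.

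\bibitem{KS}
A.\ Komyo, M.-H.\ Saito, {\it Explicit description of jumping phenomena on moduli spaces of parabolic connections and Hilbert schemes of points on surfaces}. Kyoto J.\ Math.\ {\bf 59} (2019), 515--552; arXiv:1611.00971.

\bibitem{Oht}
M.\ Ohtsuki, {\it On the number of apparent singularities of a linear differential equation}. Tokyo J.\ Math.\ {\bf 5} (1982), 23--29.

\bibitem{Poi}
H.\ Poincar\'e, {\it Sur les groupes des \'equations lin\'eaires}. Acta Math.\ {\bf 4} (1884), 201--312.

\bibitem{Xu}
X.\ Xu, {\it Regularized limits of Stokes matrices, isomonodromy deformation and crystal basis}. arXiv:1912.07196.

\end{thebibliography}
\end{document}
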